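\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\inc}[1]{\langle #1\rangle}
\newcommand{\hh}{\mathbf h}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\let\ge=\geqslant
\let\le=\leqslant

\begin{document}

\title[Multisections of the Universal Teichm\"uller Curve]
{Higher Spin Structures and Multisections of the Universal Teichm\"uller Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hubbard proved that one cannot choose a point on every marked Riemann surface of genus $g\ge3$ holomorphically. We prove that one cannot choose a non-zero positive divisor of any degree less than $cg$, where $c>0$ is an absolute constant. The order of this bound is optimal, since spin and higher spin structures give multisections of the universal Teichm\"uller curve of all degrees $n\ge g-1$.

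\smallskip\noindent
We assume no algebraicity and no invariance under the modular group. A maximum principle shows that a divisor of small degree must leave certain planar parts of a degenerating surface. The numbers of points in the remaining parts are then topological invariants, and their behaviour under Dehn twists gives a contradiction.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is positive divisors on closed Riemann surfaces of genus $g\ge2$ that depend holomorphically on the point of the Teichm\"uller space $T_g$. We ask how small the degree of such a divisor can be.

\medskip
The classical examples come from the cotangent bundle and its square roots. The zeros of a holomorphic differential give $2g-2$ points~\cite{Be1}. An odd spin structure has a section on every surface~\cite{A,Mu}, and its zeros give $g-1$ points. The natural candidates for smaller degrees are the $m$-spin structures, that is, the $m$-th roots of the cotangent bundle, whose degree is $(2g-2)/m$. Natanzon and Pratoussevitch~\cite{NP} showed that each component of the moduli space of $m$-spin surfaces is a quotient of the Teichm\"uller space. All these bundles are defined on the universal curve $\pi:V_g\to T_g$, see also Sipe~\cite{Si}. So $V_g$ carries line bundles of every degree. They can moreover be twisted by families of flat line bundles, which depend on $g$ arbitrary holomorphic functions on~$T_g$. The question is in which degrees some bundle has a section.

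\medskip\noindent
{\bf Definition:}
A {\it multisection of degree $n$} is a non-zero positive divisor $Z$ on the complex manifold $V_g$ that has degree $n$ on the fibres and has no vertical components. Here a component is {\it vertical} if it is a union of fibres.

\medskip
A multisection may contain some fibres. They lie over a proper analytic subset $I\subset T_g$, and $Z$ is the closure of its part over $T_g\setminus I$. Thus multisections are the meromorphic sections of the $n$-th fibrewise symmetric power of $V_g$.

\medskip
Hubbard~\cite{Hu} proved that $\pi$ has no holomorphic section for $g\ge3$. Earle and Kra extended his theorem to surfaces with marked points~\cite{EK1}, and studied the corresponding problem for positive divisors in~\cite{EK2,EK3}. We know of no earlier lower bound for the degree beyond Hubbard's. For algebraic multisections over the moduli space there is the Franchetta theorem, by which the degree is divisible by $2g-2$, see~\cite{AC}. That obstruction comes from the modular group and disappears over the contractible Stein manifold $T_g$.

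\medskip\noindent
Our results are collected in the next theorem.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following properties for all $g\ge2$.
\begin{enumerate}[1)]
\item Every multisection of $V_g\to T_g$ has degree at least $cg$.
\item There are multisections of every degree $n\ge g-1$.
\item Let $L$ be a holomorphic line bundle on $V_g$ of degree $n$ on the fibres, where $0<n<cg$. Then $H^0(X,L|_X)=0$ for all $X$ outside a proper analytic subset of $T_g$. In particular, for $m\ge2/c$ no holomorphic family of twists of degree zero makes an $m$-spin bundle effective on all surfaces.
\end{enumerate}
\end{thm}

The main statement is 1), and 3) is a consequence. Part 2) follows from classical facts and shows that the order of growth in 1) is correct. We do not determine the exact least degree, and our constant $c$ is not explicit.

\medskip
The proof has three steps. We first consider the sphere punctured at $0$, $\infty$ and the $d$-th roots of a bounded number of moving points. Suppose that $n$ further points move holomorphically, with $n/d$ small, and that they can reach most punctures only by colliding there. An estimate for the discriminant shows that collisions are rare, so that most of the points behave like single-valued sections. Hubbard's idea of using the Kobayashi metric and projections of norm one then excludes such a motion. The comparison of a discriminant with a height is familiar from the study of algebraic points of small degree on curves, see~\cite{ST}.

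\medskip
Next we let a closed surface degenerate to such a sphere with surfaces of positive genus attached at the punctures. Abel's theorem gives the collision property for the limit of a multisection. The rescaling method of Zalcman~\cite{Z} and Brody~\cite{Br} shows that the limit exists. Hence all points of the multisection disappear into the attached pieces. Finally we count the points in each piece. These numbers turn out to be independent of the marking, and a comparison of different degenerations shows that they all vanish.

\medskip
Section~\ref{sec-sphere} treats the sphere and section~\ref{sec-degen} the degenerations. In section~\ref{sec-weights} we study the numbers of points in the pieces. Section~\ref{sec-degrees} completes the lower bound and constructs multisections from higher spin structures.

\section{Divisors on the punctured sphere}\label{sec-sphere}

In this section we fix $s\ge5$. The letter $C$ denotes constants that depend only on~$s$. We normalise $dd^c$ so that $dd^c\log|\zeta|$ is the unit mass $[0]$ at the origin. Put $\ell(w)=\frac12\log(1+|w|^2)$, and let $\omega=dd^c\ell$ be the Fubini--Study form on $\PP$.

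\subsection{Mean values over discs}

On the unit disc consider the probability measure and the function
$$
\mu=\frac3\pi(1-|\zeta|^2)^2\,dA,\qquad
\phi(\zeta)=\int_{|\zeta|}^1(1-r^2)^3\,\frac{dr}r ,
$$
both extended by zero to $\C$. Then $dd^c\phi=\mu-[0]$ and $\phi\ge(1-|\zeta|^2)^4/8$ on the disc. In particular
\begin{equation}\label{eq-mu}
\mu\le3\phi^{1/2}\,dA.
\end{equation}
A {\it disc} in a complex manifold is a holomorphic map $\gamma$ from a neighbourhood of the closed unit disc. Its {\it centre} is $\gamma(0)$. For a function $u$ on the manifold put
$$\inc u_\gamma=\int u\circ\gamma\,d\mu-u(\gamma(0)).$$
If $u\circ\gamma$ is a difference of subharmonic functions and is smooth near $0$, then $\inc u_\gamma=\int\phi\,dd^c(u\circ\gamma)$.

The next lemma is a form of the second main theorem of value distribution theory. We prove it by Ahlfors' method of negatively curved metrics.

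\begin{lem}\label{lem-area}
Let $\zeta:S\to\C$ be a $k$-sheeted branched covering of a neighbourhood of the closed unit disc, possibly disconnected, with local degrees $e(x)$. Let $u$ be a meromorphic function on $S$. Suppose that a finite set of special points, none of them over $0$, contains all ramification points and $u^{-1}\{0,1,\infty\}$. Put
$$N=\sum_{x\ \mathrm{special}}e(x)\,\phi(\zeta(x)).$$
Then for $0\le r<1$
$$\int_{S\cap\{|\zeta|>r\}}\phi\,u^*\omega\le C\big((1-r)k+N\big).$$
\end{lem}

\begin{proof}
Let $\lambda(w)|dw|$ be the metric of curvature $-1$ on $\PP$ with cone points of order $4$ at $0,1,\infty$. Its area form dominates a multiple of $\omega$. Put $f=\lambda(u)^2|du/d\zeta|^2$. Away from the special points we have $\Delta\log f=2f$ wherever $f\ne0$, hence
$$\Delta\log(1+f)\ge\frac{2f^2}{1+f}\ge\max(0,2f-2).$$
Near a special point $x$ we have $f=O(|\zeta-\zeta(x)|^{-2})$. Let $\mathcal E(\zeta)$ and $v(\zeta)$ be the sums of $f$ and of $\log(1+f)$ over the sheets. Then $\mathcal E$ is locally integrable, $0\le v\le(k\mathcal E)^{1/2}$, and
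$$dd^cv\ge\frac1\pi(\mathcal E-k)\,dA-2\sum_{x\ \mathrm{special}}e(x)[\zeta(x)].$$
We integrate this against $\phi_r=\min(\phi,\phi(r))$, where $\phi_0=\phi$. Note that $\int\phi_r\,dA\le C(1-r)$, and that $dd^c\phi_r$ is at most the restriction of $\mu$ to $\{|\zeta|>r\}$. For $J=\int\phi_r\mathcal E\,dA<\infty$ we obtain, by \eqref{eq-mu} and the Cauchy--Schwarz inequality,
$$J\le C(1-r)k+2\pi N+\pi\int_{|\zeta|>r}v\,d\mu
\le C(1-r)k+2\pi N+C\big((1-r)kJ\big)^{1/2}.$$
Thus $J\le C((1-r)k+N)$.
\end{proof}

\subsection{Admissible hypersurfaces}

Let $M\subset\C^{s-3}$ be the space of $s$-tuples $a=(a_1,\dots,a_s)$ of distinct points of $\PP$ with $(a_1,a_2,a_3)=(0,\infty,1)$. Let $T$ be its universal covering. For $d\ge1$ put
$$P(a)=\{z\in\PP : z^d\in\{a_1,\dots,a_s\}\}.$$
We use two kinds of parameter spaces $U$ with a map $a:U\to M$. Either $U=T$ with the covering map, or $U=\C$ with a constant map. In both cases the points of $P(a(t))$ form disjoint holomorphic sections $p:U\to\PP$, which we call the {\it punctures}.

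\begin{mydef}
Let $n\ge1$. A reduced hypersurface $D\subset U\times\PP$ is {\it $n$-admissible} if
\begin{enumerate}[1.]
\item it is finite over $U$ of some degree $k\le n$ and contains the graph of no puncture,
\item there is a set $E$ of at most $n+6$ punctures such that, for $p\notin E$ and all $t\in U$, the point $p(t)$ does not have multiplicity exactly one in the fibre divisor $D_t$.
\end{enumerate}
\end{mydef}

Let $D$ be $n$-admissible and not empty, and write $D_t=z_1+\dots+z_k$. We call $t$ {\it generic} if the $z_i$ are distinct and are not punctures. For a disc $\gamma$ in $U$ with generic centre, let $S$ be the normalisation of $\gamma^*D$. It is a $k$-sheeted covering, and it carries the functions $z$, $w=z^d$ and $a_1,\dots,a_s$. We call a point of $S$ {\it special} if it is a ramification point or if $z$ is a puncture there. This defines the number $N$. Lemma~\ref{lem-area} applies to every cross-ratio of four of the points $a_1,\dots,a_s,w$, in particular to $w$ and to $a_4,\dots,a_s$.

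The function
$$G(z,z')=\log|z-z'|-\frac1d\,\ell(z^d)-\frac1d\,\ell(z'^d)$$
extends to $\PP\times\PP$. It is smooth off the diagonal, has a logarithmic pole along the diagonal, and satisfies $G\le\log2$. Hence the function
$$\Phi(t)=\sum_{i\ne j}G(z_i,z_j)+\sum_i\sum_{p\in E}G(z_i,p(t))$$
is bounded above on $U$.

\begin{lem}\label{lem-disc}
For every disc $\gamma$ with generic centre,
$$\inc\Phi_\gamma\ge\frac N2-C\,\frac nd\,(k+N).$$
\end{lem}

\begin{proof}
We have
$$dd^c(\Phi\circ\gamma)=R-\frac{2k-2+|E|}d\,\zeta_*w^*\omega-\frac1d\sum_{p\in E}\zeta_*(p^d)^*\omega,$$
where $R$ is the positive divisor coming from the poles of $G$, and $w$ and $p^d$ are regarded as functions on $S$. Each $p^d$ is one of the $a_j$. By Lemma~\ref{lem-area}, the integrals of $\phi$ against the two subtracted terms are at most $C(n/d)(k+N)$.

Consider a point of multiplicity $q$ in $D_{\gamma(\zeta_0)}$. The local degrees of the points of $S$ above it add up to $q$. If $q\ge2$, the differences of the $q$ nearby branches are $O(|\zeta-\zeta_0|^{1/q})$, so the point contributes at least $q-1\ge q/2$ to $R$. If $q=1$ and the point is special, then it is a puncture from $E$ and contributes at least $1$. Hence $\int\phi\,R\ge N/2$.
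\end{proof}

\begin{prop}\label{prop-entire}
If $n/d$ is smaller than a positive constant depending only on $s$, then for every $n$-admissible hypersurface over $U=\C$ the divisor $D_t$ is constant.
\end{prop}

\begin{proof}
Take a generic $t_0$ and the discs $\gamma(\zeta)=t_0+R\zeta$ with $R\to\infty$. Since $\Phi$ is bounded above, Lemma~\ref{lem-disc} shows that $N$ stays bounded, provided that $Cn/d\le1/4$. By Lemma~\ref{lem-area} the integrals $\int_D\phi((t-t_0)/R)\,w^*\omega$ stay bounded. The weights in these integrals increase to infinity at every point. Hence $w^*\omega=0$ on $D$.
\end{proof}

\subsection{The moduli space of punctured spheres}

Let $M'$ be the space of pairs $(a,w)\in M\times\PP$ with $w\notin\{a_1,\dots,a_s\}$. This is the moduli space of spheres with $s+1$ marked points. We equip the tangent spaces of $M$ and $M'$ with the Kobayashi norms. By Royden's theorem (\cite{Ro}, \cite[Chapter~7]{Ga}) these are the Teichm\"uller norms. Thus they are continuous, and they are dual to the $L^1$-norms on the spaces of quadratic differentials with at most simple poles at the marked points.

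The following lemma is the genus zero form of the argument of Hubbard~\cite{Hu} and Earle and Kra~\cite{EK1}. We include a short proof.

\begin{lem}\label{lem-hubbard}
At no point of $M'$ does the differential of $M'\to M$ have a complex linear right inverse of norm at most one.
\end{lem}

\begin{proof}
Let $Q\subset Q'$ be the cotangent spaces of $M$ and $M'$. The dual of such a right inverse is a projection $Q'\to Q$ of norm one. Let $\psi\ne0$ lie in its kernel. Then $\|q+\eps\psi\|\ge\|q\|$ for all $q\in Q$ and $\eps\in\C$. Differentiating at $\eps=0$ gives $\int\psi\,\bar q/|q|=0$ for $q\ne0$.

Choose a coordinate $x$ in which all marked points are finite, and put $q_0=\prod_{j=1}^5(x-a_j)^{-1}$. Then $(x-b)q_0\,dx^2\in Q$ for every $b\in\C$. Hence the function $f=\psi\,\bar q_0/|q_0|\in L^1(\C)$ satisfies $f*(\bar x/|x|)=0$. Applying $\partial/\partial\bar x$ we get $f*|x|^{-1}=0$. The Fourier transform of $|x|^{-1}$ is a non-zero multiple of $|\xi|^{-1}$. So the Fourier transform of $f$ vanishes for $\xi\ne0$, and $f=0$. This is a contradiction.
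\end{proof}

Let $\overline M{}'\to\overline M$ be the Deligne--Mumford compactification of $M'\to M$. It is the universal stable curve and has disjoint sections $\sigma_1,\dots,\sigma_s$. Over $M$ it is $M\times\PP$. The conormal bundle of $\sigma_j$ is the pull-back of $\mathcal O(1)$ under a morphism $\overline M\to\mathbb P^{s-3}$ that is an open embedding on $M$, see~\cite{Ka}. It therefore has a curvature form $\psi_j$ that is positive on $M$. Extend the dual metrics to a smooth metric on $\mathcal O(\sigma_1+\dots+\sigma_s)$, and let $F$ be the logarithm of the norm of the canonical section. Then $F$ is bounded above and
$$dd^cF=\sum_j[\sigma_j]+\theta,\qquad\sigma_j^*\theta=\psi_j,$$
with a smooth form $\theta$ on $\overline M{}'$. The cross-ratios $u$ embed $\overline M{}'$ into a product of projective lines \cite[Appendix~D]{MS}. Hence
\begin{equation}\label{eq-theta}
\theta\ge-C\sum_uu^*\omega .
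\end{equation}

\begin{lem}\label{lem-rho}
There is a continuous function $\rho\ge0$ on $M$ with the following properties.
\begin{enumerate}[1.]
\item A sequence in $M$ that converges to a point of $\overline M\setminus M$ consists, from some term on, of the centres of discs $\gamma$ with $\inc\rho_\gamma\to-\infty$.
\item Every point of $M$ is the centre of a disc $\gamma$ with $\inc\rho_\gamma<\min_j\int\phi\,\gamma^*\psi_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be minus the logarithm of the norm of the canonical section of $\mathcal O(\overline M\setminus M)$, for a smooth metric such that $h\ge1$. Near a boundary point there are coordinates in which the boundary is $x_1\cdots x_q=0$, and $h=-\sum_{i\le q}\log|x_i|+O(1)$. For a centre close to this point define $\gamma$ by $x_i(\zeta)=x_i|x_i|^{\zeta/2}$ for $i\le q$, the other coordinates being constant. As the centre tends to the boundary point,
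$$\inc{\sqrt h}_\gamma=\sqrt{h(\gamma(0))}\,\Big(\int\sqrt{1+\tfrac12\operatorname{Re}\zeta}\;d\mu-1\Big)+o(1).$$
This tends to $-\infty$ by the strict concavity of the square root. So $\rho=\kappa\sqrt h$ has Property~1 for every $\kappa>0$. It has Property~2 outside a compact set that does not depend on $\kappa$. On this compact set we use the discs $a+\zeta v$ with a fixed small vector $v\ne0$. Their integrals $\int\phi\,\gamma^*\psi_j$ have a positive lower bound, so Property~2 holds if $\kappa$ is small.
\end{proof}

\subsection{Non-existence of admissible hypersurfaces}

\begin{prop}\label{prop-sphere}
If $n/d$ is smaller than a positive constant depending only on $s$, then every $n$-admissible hypersurface over $U=T$ is empty.
\end{prop}

\begin{proof}
Assume that there is a sequence of non-empty admissible hypersurfaces with $\eta=\sqrt{n/d}\to0$. We index it by $\nu$, but omit the index from $D$, $k$, $n$, $d$ and $\eta$.

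\medskip\noindent
a) The function
$$\Psi(t)=\frac1k\Big(\frac{\Phi(t)}\eta+\sum_iF(a(t),z_i^d)\Big)-\rho(a(t))$$
is bounded above on $T$ and is finite exactly at the generic points. Choose $t_\nu$ with $\Psi(t_\nu)\ge\sup\Psi-1/\nu$. Every disc $\gamma$ in $M$ with centre $a(t_\nu)$ lifts to a disc with centre $t_\nu$, and $\inc\Psi_\gamma\le1/\nu$. We pull $\theta$ back to $S$ by the map $(a,w)$. Lemma~\ref{lem-disc} gives, for large $\nu$ and uniformly in $\gamma$,
\begin{equation}\label{eq-max}
\frac N{3\eta k}+\frac1k\int_S\phi\,\theta\le\inc\rho_\gamma+o(1).
\end{equation}
By \eqref{eq-theta} and Lemma~\ref{lem-area} we have $\int_S\phi\,\theta\ge-C(k+N)$. Hence
\begin{equation}\label{eq-N}
\frac N{4\eta k}\le\inc\rho_\gamma+C .
\end{equation}
By Property~1 in Lemma~\ref{lem-rho}, the points $a(t_\nu)$ do not accumulate at the boundary. We may assume that they converge to a point $a^*\in M$.

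\medskip\noindent
b) Let $\gamma$ be a fixed disc in $M$ with centre $a^*$. For large $\nu$ we translate it in $\C^{s-3}$ so that its centre becomes $a(t_\nu)$, and form $S$ and $N$ for the translated disc. By \eqref{eq-N} we have $N=o(k)$.

For $0<r<1$ call a point of $D_{t_\nu}$ {\it $r$-regular for $\gamma$} if its component of $S\cap\{|\zeta|<r\}$ contains no special point. Such a component is a single sheet, and $(a,w)$ maps it into $M'$. By the Riemann--Hurwitz formula, the degree of any other component is at most the sum of $e(x)$ over its special points. So at most $N/\phi(r)=o(k)$ points are not $r$-regular.

\medskip\noindent
c) Let $K\subset\PP\setminus\{a_1^*,\dots,a_s^*\}$ be compact. We claim that only $o(k)$ points $z$ of $D_{t_\nu}$ have $z^d\in K$.

Otherwise a fixed positive proportion of them do so along a subsequence. Let $v_2,v_3,\dots$ be a dense sequence in the unit tangent sphere at $a^*$. By the definition of the Kobayashi norm there are discs $\gamma_i$ with centre $a^*$ and $\gamma_i'(0)=(1-1/i)v_i$. By b), for every $q$ there are $\nu\ge q$ and a point $z$ of $D_{t_\nu}$ with $z^d\in K$ that is $(1-1/i)$-regular for $\gamma_i$ for all $i\le q$. Near $(t_\nu,z)$ the hypersurface $D$ is a graph, so $(a,w)$ defines a germ of a holomorphic section of $M'\to M$. This germ continues along the translate of $\gamma_i$ to $|\zeta|<1-1/i$. Hence its differential $L_q$ satisfies
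$$\|L_qv_i\|\le(1-1/i)^{-2}\qquad(2\le i\le q).$$
A subsequence of the $L_q$ converges to a linear right inverse at a point of $\{a^*\}\times K$. Every tail of the sequence $v_i$ is dense, so the limit has norm at most one. This contradicts Lemma~\ref{lem-hubbard}.

\medskip\noindent
d) By Lemma~\ref{lem-rho} there is a disc $\gamma$ with centre $a^*$ and
$$\inc\rho_\gamma<b:=\min_j\int\phi\,\gamma^*\psi_j .$$
Fix $0<r<r''<r'<1$. We split the integral $\int_S\phi\,\theta$ for the translates of $\gamma$ into three parts.

The part over $|\zeta|>r$ is at least $-C(1-r)k-o(k)$, by \eqref{eq-theta} and Lemma~\ref{lem-area}.

By b) and c) there are $k-o(k)$ points of $D_{t_\nu}$ that are $r'$-regular and whose $d$-th powers approach the set $\{a_1^*,\dots,a_s^*\}$ uniformly. On their sheets the functions $w$ omit $0,1,\infty$, so they form a normal family. Moreover $w$ nowhere equals any $a_j$ on these sheets. By Hurwitz's theorem every limit function is therefore one of the functions $a_j\circ\gamma$. Hence each of these sheets contributes, over $|\zeta|\le r$, at least
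$$\min_j\int_{|\zeta|\le r}\phi\,\gamma^*\psi_j-o(1),$$
with a uniform error term.

The other $o(k)$ sheets form a branched covering of $|\zeta|<r'$. We apply Lemma~\ref{lem-area} to it in the variable $\zeta/r''$. The function $\phi(\zeta/r'')$ is at most $\phi(\zeta)$, and is comparable with it on $|\zeta|\le r$. So these sheets contribute at least $-o(k)$ over $|\zeta|\le r$.

Letting $\nu\to\infty$ and then $r\to1$ we get $\liminf k^{-1}\int_S\phi\,\theta\ge b$. This contradicts~\eqref{eq-max}.
\end{proof}

We now fix $c_0\in(0,1)$ such that Propositions~\ref{prop-entire} and~\ref{prop-sphere} hold whenever $5\le s\le8$ and $n\le c_0d$.

\section{Degenerations of multisections}\label{sec-degen}

In this section and the next, $Z$ is a multisection of $V_g\to T_g$ of degree $n\le c_0d$.

\subsection{Cores}

A {\it configuration} is a set $A\subset\C^*$ with $3\le|A|\le6$. Its punctures are $0$, $\infty$ and the $d$-th roots of the points of $A$. Near a puncture $p$ we use the coordinate $x=z-p$, or $x=1/z$ if $p=\infty$. For small $\eps$ let $B(A,\eps)$ be the complement in $\PP$ of the discs $|x|\le\eps$.

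\begin{mydef}
A {\it core of type $A$} in a closed oriented surface is an orientation-preserving embedding $\iota$ of some $B(A,\eps)$ with the following property. For all but at most six punctures $p$, a circle around $p$ cuts off, on the side of $p$, a subsurface of positive genus with no other boundary. Such a subsurface is called a {\it tail}.
\end{mydef}

\begin{prop}\label{prop-empty}
For every compact family of configurations of a fixed cardinality and every small $\delta>0$ there is an $\eps\in(0,\delta)$ with the following property. If $A$ belongs to the family, $X$ is a fibre of $V_g$, and $\iota:B(A,\eps)\to X$ is a conformal core, then $Z$ does not meet $\iota(B(A,\delta))$.
\end{prop}

The proof takes up the rest of this section. Assume that there are counterexamples $\iota_\nu:B(A_\nu,\eps_\nu)\to X_\nu$ with $\eps_\nu\to0$.

We may assume that $X_\nu\notin I$. Indeed, a non-zero quadratic differential does not vanish on an open set. Hence the deformations of $X_\nu$ supported outside $\iota_\nu(B(A_\nu,2\eps_\nu))$ fill a neighbourhood of $X_\nu$ in $T_g$. Since $Z$ is the closure of its part over $T_g\setminus I$, one of these deformations is a counterexample outside $I$, with $2\eps_\nu$ in place of $\eps_\nu$.

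We rescale $z$ so that $1\in A_\nu$, which changes the radii by bounded factors. After passing to a subsequence, we may assume that $A_\nu\cup\{0,\infty\}$ is given by $a(t_\nu)$ for a convergent sequence $t_\nu$ in $T$, where $s=|A_\nu|+2$. We may also assume that the set of punctures with tails and the genera of the tails do not depend on $\nu$.

Now we move the punctures. Remove from $X_\nu$ the closure of $\iota_\nu(B(A_\nu,2\eps_\nu))$, and glue in $B(a(t),\eps_\nu)$ along the annuli $\eps_\nu<|x|<2\eps_\nu$ by means of the coordinates $x$. We obtain holomorphic families $X_\nu(t)$ over simply connected domains that exhaust $T$, with $X_\nu(t_\nu)=X_\nu$. They are induced by holomorphic maps to $T_g$. Let $Z_\nu$ be the pull-back of $Z$ with its vertical components removed. Let $Z_\nu^\circ$ be its part inside the cores, regarded as lying in $T\times\PP$. By assumption,
\begin{equation}\label{eq-acc}
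\text{the sets $Z_\nu^\circ$ accumulate at a point outside the graphs of the punctures.}
\end{equation}

\subsection{Differentials on the tails}

\begin{lem}\label{lem-form}
Let $Y_\nu$ be closed Riemann surfaces of a fixed genus $h\ge1$ that contain conformal discs $|\xi|<R_\nu$ with $R_\nu\to\infty$. Then along a subsequence there are holomorphic differentials on $Y_\nu$ that converge locally uniformly on $\C$ to $dH(\xi)$, where $H$ is a non-constant entire function.
\end{lem}

\begin{proof}
We use Cartwright's theorem \cite[Theorem~2.3]{Ha}: if $f=\sum c_j\xi^j$ takes each value at most $q$ times in the unit disc, then $|f(\xi)|\le C_q\max_{j\le q}|c_j|\,(1-|\xi|)^{-2q}$. Consider non-zero holomorphic functions on the discs $|\xi|<R_\nu$ that are constant or at most $q$-valent. If we scale them so that $\max_{j\le q}|c_j|=1$, then by this theorem a subsequence converges to a non-zero entire function.

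Choose a point $y\in Y_\nu$ outside the disc and a non-constant function $u$ whose only pole is at $y$, of order at most $h+1$. Let $y_1,\dots,y_r$ be the zeros of $du$, with multiplicities, so that $r\le3h$. Let $\alpha\ne0$ be a holomorphic differential, and define $v$ by
$$\alpha=\frac{v\;d(u-u(0))}{\prod_i(u-u(y_i))}.$$
Then $v$ is holomorphic off $y$ and has a pole of order at most $3h(h+1)$. So the preceding remark applies to $v$, to $u-u(0)$ and to each $u-u(y_i)$. The limit of the multiples of $u-u(0)$ vanishes at $0$, hence it is not constant. Thus suitable multiples of $\alpha$ converge to a non-zero differential outside a discrete set. By the maximum principle they converge on all of $\C$.
\end{proof}

\subsection{Limits of divisors}

We treat two situations together. The first is the sequence $Z_\nu$ over $U=T$. In the second we pull the families back by holomorphic maps from discs exhausting $U=\C$ that converge to a constant map into $T$, and remove the vertical components again. We assume that these pull-backs are divisors and keep the notation $Z_\nu$.

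\begin{mydef}
The sequence $Z_\nu$ is {\it sparse} if every point of $U$ has a neighbourhood $W$ with the following property. There are finitely many open discs $O_j\subset\PP$, whose closures stay away from the punctures over $W$, such that for each large $\nu$ the set $Z_\nu^\circ$ misses one of the sets $W\times O_j$.
\end{mydef}

We use two theorems of Bishop~\cite{Bi}. A sequence of positive divisors of locally bounded volume has a convergent subsequence. The closure of a hypersurface in the complement of an analytic set is analytic, if its volume is locally finite near that set. We also recall that convergence of positive divisors implies convergence of their supports and of their local Weierstrass polynomials.

\begin{lem}\label{lem-limit}
If $Z_\nu$ is sparse, then a subsequence of $Z_\nu^\circ$ converges outside the graphs of the punctures. The closure $D$ of the support of the limit is an $n$-admissible hypersurface, possibly empty.
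\end{lem}

\begin{proof}
a) We first construct the limit. By a diagonal argument we may work over one neighbourhood $W$ and assume that all $Z_\nu^\circ$ miss $W\times O$. Then $Z_\nu$ is finite over $W$ of degree $n$. For this step choose a coordinate $z$ with $\infty\in O$, and put
$$q(t,z)=\prod_p(z-p(t)),\qquad\chi=|q|^2+|zq|^2 .$$
Fix $\lambda\in(0,1)$. For large $\nu$ the function $\max(\chi,\lambda)$ equals $\lambda$ near the boundary of the core. Extended by $\lambda$, it is plurisubharmonic on the total space of the family away from $z=\infty$. Its sum over the fibres of $Z_\nu$ is a plurisubharmonic function on $W$, bounded independently of $\nu$ and $\lambda$. So the Laplacian of this sum has uniformly bounded mass on compact sets.

Let $\beta$ be a Euclidean K\"ahler form on $W$. The map $(t,z)\mapsto(t,q,zq)$ is an immersion, so on compact sets $dd^c|z|^2$ is at most a constant times $\beta+dd^c\chi$. It follows that the volume of $Z_\nu^\circ\cap\{\chi>\lambda\}$ over a compact subset of $W$ has a bound that is independent of $\lambda$ and holds for all large $\nu$. By Bishop's theorems a subsequence converges outside the graphs of the punctures, and the closure of the limit is a divisor $Z_\infty$. This divisor misses $W\times O$. Hence it is finite over $W$, of degree at most $n$. By construction it contains the graph of no puncture.

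\medskip\noindent
b) Next we define the set $E$. Let $p$ be a puncture with a tail, and let $t_0\in U$. Choose a small $r$ such that $D_{t_0}$ has no point in $0<|x|\le r$. For $t$ near $t_0$ and large $\nu$ the fibre $Z_\nu(t)$ misses the circle $|x|=r$. Let $Y_\nu'$ be the tail cut off by this circle. As a Riemann surface it does not depend on $t$. We define the {\it excess} at $p$ as
$$\deg Z_\nu(t)|_{Y_\nu'}-\deg Z_\infty(t)|_{\{|x|<r\}}.$$
For large $\nu$ it is non-negative and depends neither on $r$ nor on $t$ near $t_0$. Pass to a subsequence on which the excesses at one base point do not depend on $\nu$. Since $U$ is connected, they take the same values at any other point for large $\nu$. Their sum is at most $n$. Let $E$ consist of the punctures with positive excess and the punctures without tails. Then $|E|\le n+6$.

\medskip\noindent
c) Suppose that $p\notin E$ and that $p(t_0)$ has multiplicity one in $D_{t_0}$. Near this point $D$ is a graph $x=f(t)$ with $f(t_0)=0$ and $f\not\equiv0$. Let $e$ be its multiplicity in $Z_\infty$. Choose a small closed analytic disc $\Delta\subset U$ centred at $t_0$ on which $f$ has no other zero. The excess is zero, so for large $\nu$ and $t\in\Delta$ the divisor $Z_\nu(t)$ has exactly $e$ points in $Y_\nu'$. For $t$ near $\partial\Delta$ they all converge to $f(t)$.

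Close up $Y_\nu'$ by the disc $\{|x|\ge r\}\cup\{\infty\}$. The resulting surface has positive genus and contains the disc $|\xi|<1/\eps_\nu$, where $\xi=1/x$. Take the differentials from Lemma~\ref{lem-form}. Their traces over the $e$ points are holomorphic differentials on $\Delta$. Near $\partial\Delta$ these traces converge to $e\,dH(1/f)$, so by the maximum principle they converge on $\Delta$. Hence $dH(1/f)$ extends holomorphically to $t_0$, and $H(1/f)$ is bounded. But $1/f$ takes all sufficiently large values. Thus $H$ is constant, which is a contradiction.
\end{proof}

\begin{lem}\label{lem-sparse}
The sequence $Z_\nu$ over $T$ is sparse.
\end{lem}

\begin{proof}
Suppose that the condition fails at $t_0$. Choose discs $O_0,\dots,O_n$ whose closures are disjoint and contain no point of $P(a(t_0))$. Along a subsequence there are points $t_{\nu,j}\to t_0$ such that the fibre $Z_\nu(t_{\nu,j})$ meets $O_j$. Since $Z_\nu$ has no vertical components, we can choose them so that these fibres are finite. Lagrange interpolation in a chart gives polynomial maps $\gamma_\nu$ with $\gamma_\nu(j)=t_{\nu,j}$ for $0\le j\le n$. They converge to $t_0$ uniformly on discs $|\zeta|\le R_\nu$, for suitable $R_\nu\to\infty$.

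Pull $Z_\nu$ back by $\gamma_\nu$ and remove the vertical components. The base now has dimension one, so we get a continuous family of divisors of degree $n$. Let $K_{\nu,j}$ be the compact set of those $\zeta$ with $|\zeta|\le R_\nu$ for which the divisor meets $\overline{O}_j$. It contains $j$, and the $n+1$ sets $K_{\nu,j}$ have no common point. So the continuous function
$$r_\nu(\zeta)=\max_j\dist(\zeta,K_{\nu,j})$$
is positive, and $r_\nu(0)\le n$. Let $(R_\nu-|\zeta|)/r_\nu(\zeta)$ attain its maximum $\Lambda_\nu\ge R_\nu/n$ at $\zeta_\nu$, and introduce the parameter $t$ by $\zeta=\zeta_\nu+r_\nu(\zeta_\nu)t$.

For $|t|\le\Lambda_\nu/2$ we have $r_\nu(\zeta)\ge r_\nu(\zeta_\nu)/2$. Hence over the open disc of radius $1/2$ about such a $t$ the divisors miss one of the $O_j$. Thus the rescaled sequence over $\C$ is sparse, and Lemma~\ref{lem-limit} gives an $n$-admissible limit $D$. By construction $D$ meets each of the sets $\{|t|\le1\}\times\overline O_j$. But by Proposition~\ref{prop-entire} the divisor $D_t$ is constant, and it has at most $n$ points. This is a contradiction.
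\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-empty}]
By Lemmas~\ref{lem-sparse} and~\ref{lem-limit} a subsequence of $Z_\nu^\circ$ has an $n$-admissible limit over $T$. Statement \eqref{eq-acc} holds for every subsequence, so this limit is not empty. This contradicts Proposition~\ref{prop-sphere}.
\end{proof}

\section{Weights of cores}\label{sec-weights}

Let $\Sigma$ be the oriented reference surface of genus $g$, and let $\Mod$ be its mapping class group. A complex structure on $\Sigma$ identifies $\Sigma$ with a fibre of $V_g$, and this identification depends continuously on the structure.

\subsection{Definition of the weights}

We now consider smooth cores in $\Sigma$. By adding collars, such a core $\iota$ can be defined on the closure of $B(A,\eps)$ for arbitrarily small $\eps$, uniquely up to isotopy. The components of its complement are called its {\it pieces}.

\begin{mydef}
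Take $\delta$ and $\eps$ as in Proposition~\ref{prop-empty}, and a complex structure on $\Sigma$ for which $\iota$ is conformal on $B(A,\eps)$. Then $Z$ cuts out a divisor of degree $n$ in $\Sigma\setminus\iota(B(A,\delta))$. The {\it weight} of a piece is the degree of the part of this divisor in the corresponding component.
\end{mydef}

The Beltrami coefficients of these complex structures form a convex set. Hence the weights do not depend on the structure, and so they do not depend on $\eps$ and $\delta$ either.

\begin{lem}\label{lem-rules}
The weights have the following properties.
\begin{enumerate}[1.]
\item They are constant along every smooth path of cores, during which the configuration may move.
\item Let $\iota$ and $\iota'$ be cores of types $A$ and $A'$. Let $\Delta_a\subset\C^*$, $a\in A$, be disjoint closed topological discs around the points of $A$ whose interiors cover $A'$. Suppose that $\iota(z)=\iota'(z)$ whenever $z^d$ lies outside these discs. Then the weight of a piece of $\iota$ is the sum of the weights of the pieces of $\iota'$ inside it.
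\end{enumerate}
\end{lem}

\begin{proof}
For 1, apply Proposition~\ref{prop-empty} to the compact path of configurations and choose a path of complex structures. For 2, contract the interior of each $\Delta_a$ towards $a$ by an isotopy, and lift this isotopy to the $z$-sphere. By 1 we may thus assume that $\iota=\iota'$ on $B(A,\eps)$, where $\eps$ is small enough for $A$. Now take $\eps'$ small enough for $A'$ and such that $B(A',\eps')\supset B(A,\eps)$. A complex structure for which $\iota'$ is conformal on $B(A',\eps')$ computes the weights of both cores.
\end{proof}

\subsection{Weights and Dehn twists}

\begin{mydef}
Let $A_0=\{\pm1,\pm i\}$. Its punctures are $0$, $\infty$ and the points $p_j=\exp(2\pi ij/4d)$, where $j$ is taken modulo $4d$. A core of type $A_0$ is {\it standard} if its pieces at $0$ and $\infty$ are discs and its piece at each $p_j$ is a tail $Y_j$ of genus $h_j\ge2$. We write $\hh=(h_1,\dots,h_{4d})$, so that $\sum h_j=g$.
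\end{mydef}

\begin{lem}\label{lem-dehn}
The weights of a standard core depend only on $\hh$.
\end{lem}

\begin{proof}
We use the following model. Near each $p_j$ cut $2h_j$ small holes in the sphere, centred on the unit circle, and glue them in consecutive pairs. This gives a surface of genus $g$ with a standard core $\iota$. By the classification of surfaces, every standard core with the same $\hh$ is of the form $f\iota$ with $f\in\Mod$. Let $\mathbf w$ denote the vector of weights, indexed by the punctures. We have to show that the subgroup
$$H=\{\tau\in\Mod : \mathbf w(f\tau\iota)=\mathbf w(f\iota)\text{ for all }f\in\Mod\}$$
is equal to $\Mod$.

By Lickorish's theorem~\cite{L}, the group $\Mod$ is generated by the Dehn twists about the following $3g-1$ curves: the meridians of the $g$ handles, their longitudes, and the $g-1$ curves that surround the second hole of one handle together with the first hole of the next. Twists about curves inside tails fix $\iota$, so they belong to $H$. It remains to consider the curve $x$ that surrounds the last hole of $Y_j$ and the first hole of $Y_{j+1}$.

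On the short arc of the unit circle from $p_j^d$ to $p_{j+1}^d$ choose two more points, $a'$ near $p_j^d$ and $b'$ near $p_{j+1}^d$. Put $A'=A_0\cup\{a',b'\}$. Each $p_l$ with $l\equiv j$ or $l\equiv j+1\pmod4$ now has a companion puncture $p_l'$. We define a core $\iota'$ of type $A'$ by dividing the holes near $p_l$ between $p_l$ and $p_l'$.
\begin{enumerate}[$\bullet$]
\item The puncture $p_j'$ receives the last hole of $Y_j$, and $p_{j+1}'$ the first hole of $Y_{j+1}$.
\item For the other $l\equiv j$, the puncture $p_l'$ receives the last pair of holes of $Y_l$.
\item For the other $l\equiv j+1$, it receives the first pair of holes of $Y_l$.
\end{enumerate}
All other holes stay with $p_l$. Since $h_l\ge2$, the only punctures without tails are $0$, $\infty$, $p_j$, $p_j'$, $p_{j+1}$ and $p_{j+1}'$. So $\iota'$ is indeed a core.

Let $a'$ and $b'$ make one full turn around each other. For every $f$, this motion lifts to a path of cores from $f\iota'$ to $f\tau\iota'$ that returns each puncture to its place. Here $\tau$ is the product of the Dehn twists about the $d$ disjoint curves that surround $p_l'$ and $p_{l+1}'$, for $l\equiv j$. One of these curves is $x$. The two parts of Lemma~\ref{lem-rules} together show that $\tau\in H$.

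The longitude $y$ of the last handle of $Y_j$ meets $x$ once and misses the other $d-1$ curves. Write $\tau_x$ and $\tau_y$ for the twists about $x$ and $y$. The braid relation gives
$$\tau\tau_y\tau^{-1}=\tau_x\tau_y\tau_x^{-1}=\tau_y^{-1}\tau_x\tau_y .$$
Since $\tau$ and $\tau_y$ belong to $H$, so does $\tau_x$.
\end{proof}

\subsection{Moving handles between the tails}

\begin{lem}\label{lem-zero}
If $g\ge9d$, then all tails of all standard cores have weight zero.
\end{lem}

\begin{proof}
Let $w_l(\hh)$ be the weight of the tail at $p_l$.

\medskip\noindent
a) Let $j'=j+1$ or $j'=j+2$. Join $p_j$ and $p_{j'}$ by an arc inside the unit disc, in the sector between them. This sector has angle at most $\pi/d$, so $z\mapsto z^d$ maps the arc injectively. A thin disc around the image contains exactly two points of $A_0$. Remove the $d$ preimages of this disc from a standard core. This merges $d$ pairs of tails and leaves a core whose configuration has three points.

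Suppose that $\hh'$ is obtained from $\hh$ by moving one handle between the positions $j$ and $j'$. Then there are standard cores for $\hh$ and $\hh'$ with the same merged core. By Lemma~\ref{lem-rules} this move changes neither the weights at $0$ and $\infty$ nor the weights $w_l$ with $l\not\equiv j,j'\pmod4$.

These moves connect any two vectors $\hh$. Hence the total weight $W$ of the tails does not depend on $\hh$. Now fix a residue class $r$ modulo $4$. The positions outside this class are connected to each other by steps of length one and two. Hence for $l\equiv r$ the weight $w_l(\hh)$ depends only on the entries $h_i$ with $i\equiv r$.

\medskip\noindent
b) Suppose that the entries $h_i$ with $i\equiv r$ are all equal. Composing a core with the rotation through $2\pi/d$ shifts the indices of the genera and of the weights by four. By a), the $d$ weights $w_l$ with $l\equiv r$ are therefore equal. Their sum is at most $n<d$, so they vanish.

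\medskip\noindent
c) Put $W_r=\sum_{l\equiv r}w_l$ and $t_r=\sum_{l\equiv r}(h_l-2)$ for $r=1,\dots,4$. The $t_r$ are arbitrary non-negative integers with sum $q=g-8d\ge d$. By a), the number $W_r$ is determined by the entries of $\hh$ in the class $r$. Since $\sum W_r=W$, it is also determined by the entries outside this class. Therefore $W_r=f_r(t_r)$ for some function $f_r$, and $f_r(0)=f_r(d)=0$ by b).

For $0\le t<q$ we compare the vectors $(t+1,0,q-t-1,0)$ and $(t,1,q-t-1,0)$. This gives $f_1(t+1)=f_1(t)+f_2(1)$, so $f_1(t)=tf_2(1)$. From $f_1(d)=0$ we get $f_1=0$. The vector $(q,0,0,0)$ now gives $W=f_1(q)=0$.
\end{proof}

\section{Degrees of multisections}\label{sec-degrees}

\subsection{The lower bound}

\begin{thm}\label{thm-lower}
Every multisection of $V_g\to T_g$ has degree $n>c_0\lfloor g/16\rfloor$.
\end{thm}

\begin{proof}
Put $d=\lfloor g/16\rfloor$ and assume that $1\le n\le c_0d$. Take two spheres, each with holes at $p_1,\dots,p_{4d}$, and join them by a tube between their holes at $p_1$. Attach tails of genus at least two to the other $2(4d-1)$ holes so that the total genus is $g$. This is possible because $g\ge16d$.

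The resulting surface contains two standard cores. Each of them, together with its discs at $0$ and $\infty$, lies in a tail of the other. Choose a complex structure for which both cores are conformal on $B(A_0,\eps)$ with $\eps$ small. By Lemma~\ref{lem-zero} all $n$ points of $Z$ lie in the two discs of the first core, and they also all lie in the two discs of the second core. These four discs are disjoint, which is a contradiction.
\end{proof}

\subsection{Multisections from higher spin structures}

\begin{lem}\label{lem-stein}
Let $L$ be a holomorphic line bundle on $V_g$ of degree $n>0$ on the fibres. Then either $H^0(X,L|_X)=0$ for all $X$ outside a proper analytic subset of $T_g$, or there is a multisection of degree $n$.
\end{lem}

\begin{proof}
By Grauert's theorems the sheaf $\pi_*L$ is coherent, and its rank equals $\dim H^0(X,L|_X)$ outside a proper analytic subset. The manifold $T_g$ is Stein~\cite{BE}. So if the rank is positive, Cartan's Theorem~A gives a non-zero section of $L$. Its divisor, with the vertical components removed, is a multisection of degree $n$.
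\end{proof}

\begin{prop}\label{prop-exist}
There are multisections of every degree $n\ge g-1$.
\end{prop}

\begin{proof}
The manifold $V_g$ is the quotient of the contractible Bers fibre space by the surface group, which acts on the fibres by M\"obius transformations $\gamma$, see~\cite{Be2}. An $m$-spin structure on one fibre is a system of $m$-th roots of the functions $1/\gamma'$ that satisfies the cocycle identity. It exists whenever $m$ divides $2g-2$, see~\cite{NP}. The roots continue holomorphically to the whole fibre space. The cocycle identity persists, because its defect is a continuous function with values in the roots of unity. So every $m$-spin structure extends to a line bundle on $V_g$, as in~\cite{Si}.

For $n\ge g$ take the $n$-th power of a $(2g-2)$-spin bundle. It has sections on all fibres by the Riemann--Roch theorem. For $n=g-1$ take an odd $2$-spin bundle. It has sections on all fibres because the parity of $\dim H^0$ is constant in families~\cite{A,Mu}. In both cases Lemma~\ref{lem-stein} gives a multisection.
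\end{proof}

\medskip\noindent
Putting these statements together, we arrive at the theorem of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Put $c=c_0/32$. For $g\ge16$ we have $\lfloor g/16\rfloor\ge g/32$, so 1) follows from Theorem~\ref{thm-lower}. For $g<16$ it follows from $n\ge1$. Part 2) is Proposition~\ref{prop-exist}. Part 3) follows from 1) and Lemma~\ref{lem-stein}, since $(2g-2)/m<cg$ for $m\ge2/c$.
\end{proof}

\begin{rem}
Multisections can be pulled back to $T_g$. Hence the same lower bound holds for analytic multisections of the universal curve over $T_g/\Gamma$, for every subgroup $\Gamma$ of the modular group. This includes the Torelli space and all components of the moduli spaces of closed higher spin surfaces.
\end{rem}

\end{document}
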